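\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\A}{\mathbb A}\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}\newcommand{\PP}{\mathbb P}\newcommand{\cO}{\mathcal O}
\newcommand{\bq}{\mathbf q}\newcommand{\bt}{\mathbf t}
\newcommand{\bw}{\mathbf w}\newcommand{\bz}{\mathbf z}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Eis}{Eis}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tate}{Tate}
\newcommand{\mat}[4]{\left[\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right]}

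\begin{document}
\title[Torsion points and central zeros]{Torsion points on elliptic curves and central zeros of Rankin--Selberg $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if an elliptic curve $E$ over $\Q$ has a rational point of order $N$, then $L(s,f\times E)$ vanishes at its center for every newform $f$ of weight $3$ and level $N$. We prove a similar result for rational points on arbitrary modular curves, provided that the $j$-invariant has large denominator. These are the zeros which the conjecture of Beilinson and Bloch attaches to the fibers of elliptic modular surfaces. Root numbers do not explain them: we obtain infinitely many cuspidal representations of $\GL_4$ with a central zero and with no self-dual twist. The proof applies Hilbert reciprocity to modular parametrizations and Siegel units, and rests on an explicit reciprocity law on the Tate curve.
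\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Algebraic cycles and central zeros}

The conjecture of Beilinson and Bloch \cite{Bei,Blo} contains the following assertion.
\begin{itemize}
\item[$(*)$] If a homologically trivial cycle over $\Q$ has a nonzero component in a motive, then the $L$-function of that motive vanishes at its center.
\end{itemize}
Coates and Wiles \cite{CW} proved $(*)$ for elliptic curves with complex multiplication. By Kato \cite{Kat}, it holds for points on the abelian varieties attached to newforms of weight $2$. In particular, it holds for the divisor $(b)-(\text{cusp})$, where $b$ is a rational point of the modular curve $X_1(N)$.

The same point $b=(E,P)$ also gives a cycle in weight $3$. Let $N\geq5$ and let $\mathcal E\to X_1(N)$ be the elliptic modular surface, so that $E$ is the fiber over $b$. On the threefold $\mathcal E\times E$, consider the $1$-cycle
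$$\Delta_b=\{(x,x):x\in E\}-\{(-x,x):x\in E\}.$$
It is homologically trivial, because the restriction $H^1(\mathcal E)\to H^1(E)$ is zero. The motive $M(f)$ of a newform $f$ of weight $3$ and level $N$ occurs in $H^2(\mathcal E)$. So $\Delta_b$ has a component in $M(f)\otimes H^1(E)$. Its complex Abel--Jacobi image is given by the Eichler integrals of $f$ at $b$, so it is nonzero for a very general complex fiber. The relevant $L$-function is the Rankin--Selberg $L$-function $L(s,f\times E)$, with center $s=2$.

For fibers with complex multiplication, such cycles are the generalized Heegner cycles of Bertolini, Darmon and Prasanna \cite{BDP}, and the corresponding zeros come from the sign of the functional equation. For the other fibers, the $L$-function need not even be self-dual. Table \ref{tab} records where the zero comes from in each case.

\begin{table}[ht]
\centering\caption{}\label{tab}
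\begin{tabular}{|l|c|c|}\hline
Weight of $f$& CM fiber & Non-CM fiber\\ \hline
$2$ & Kato (2004) & Kato (2004)\\ \hline
$3$ & Root number & Theorem \ref{main}\\ \hline
\end{tabular}
\end{table}

\subsection{Results}

Our main result establishes $(*)$ for the cycles $\Delta_b$ at every noncuspidal rational point of $X_1(N)$.

\begin{thm}\label{main}
Let $E$ be an elliptic curve over $\Q$ with a rational point of order $N$. For every newform $f$ of weight $3$ and level dividing $N$, we have
$$L(2,f\times E)=0.$$
\end{thm}

By Mazur's theorem \cite{Maz1}, the cases with content are $N=7,8,9,10,12$. In each of them, $E$ moves in a non-isotrivial family over $\PP^1$. The case $N=10$ has the following consequence.

\begin{cor}\label{GL4}
There are infinitely many unitary cuspidal automorphic representations $\Pi$ of $\GL_{4,\Q}$, no two of them twists of each other, such that $L(1/2,\Pi)=0$ and no twist of $\Pi$ by a Hecke character is self-dual.
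\end{cor}

We also treat arbitrary modular curves (Theorem \ref{general}). Here we state only the case of $X_0(N)$.

\begin{thm}\label{isog}
Let $f$ be a newform of weight $3$, level $N$ and character $\varepsilon$. Let $E$ be an elliptic curve over $\Q$ with a cyclic subgroup of order $N$ on which $\Gal(\ol\Q/\Q)$ acts by a character $\xi$ with values in $(\Z/N)^\times$. Regard $\varepsilon\circ\xi$ as a Dirichlet character via arithmetic Frobenius elements. If $j(E)$ lies outside a finite set depending only on $N$, then
$$L\big(2,(f\otimes(\varepsilon\circ\xi)^{-1})\times E\big)=0.$$
\end{thm}

\subsection{Relation to previous works}

The closest results come from the Euler system of Beilinson--Flach elements \cite{BDR,LLZ,KLZ}. Kings, Loeffler and Zerbes \cite{KLZ} proved that if $L(2,f\times E)\neq0$, then the $p$-adic Bloch--Kato Selmer group is finite, under hypotheses which include ordinarity at $p$ and large Galois image. To deduce Theorem \ref{main} from this, one would need for each $E$ such a prime $p$ at which the \'etale Abel--Jacobi image of $\Delta_b$ is nonzero. We bound no Selmer group. We work at a prime where $E$ has bad reduction, and we assume nothing about $f$ at that prime. A similar family of zeros, for symmetric cube $L$-functions, was observed numerically by Shnidman and Sweeting \cite{SS}.

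Several of our ingredients have a history. The combination of a global reciprocity law with an explicit local one goes back to Coates and Wiles. Our cohomology class is modeled on the Beilinson--Flach classes and on Kato's zeta elements. The points that we pair with Siegel units are the self-points studied by Wuthrich \cite{Wut}. The last step of the proof is a form of Mazur's formal immersion argument \cite{Maz2}.

\subsection{Hilbert reciprocity}

The curve $E$ plays two roles: it is a point of the modular tower, and it is a quotient of the modular tower. Suppose that $E$ has split multiplicative reduction at $p$. Evaluating modular parametrizations at the point $E$, we get a measure on the space of lines in the Tate module $V_p(E)$, with values in $E(\ol\Q)$. Siegel units give a measure on $V_p(E)$, with values in $\ol\Q^\times$. A line and a vector outside it determine a linear form on $V_p(E)$. We use this form to contract the cup product of the two Kummer classes to a Brauer class.

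The invariants of this class vanish away from $p$. At $p$, we show that the invariant is $\int_0^qF\,dq/q$, where $q$ is the Tate parameter of $E$, and $F$ is the product of a form of weight $2$ attached to $E$ with an Eisenstein series of weight $1$. If $L(2,f\times E)\ne0$, then $f$ is a combination of such products. Reciprocity then forces $\int_0^qf\,dq/q=0$, which is impossible when the first term of this series dominates.

\subsection{What is not proved}
We prove the vanishing asked for by $(*)$ outright. We do not prove that $\Delta_b$ is nonzero for each $b$, and we do not determine the order of vanishing. On a general modular curve, our method says nothing about points with integral $j$-invariant.

\subsection{Structure of the paper}
In \S\ref{S2}, we introduce the two measures, and state a reciprocity theorem and the general vanishing theorem. The reciprocity theorem is proved in \S\ref{S3}. In \S\ref{S4}, we deduce all the results on $L$-values.

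\subsection{Notations and conventions}
Let $\A_f$ be the ring of finite adeles of $\Q$, and $G=\GL_2(\A_f)$. A superscript $p$ means the component away from $p$. Vectors are columns, with standard basis $e_1,e_2$. We identify $x\in\Q_p$ with the line through $xe_1+e_2$ in $\PP^1(\Q_p)$, so that $\infty$ is the line through $e_1$. For a field $k$, let $G_k$ be its absolute Galois group. The valuation $v_p$ on $\ol\Q_p$ satisfies $v_p(p)=1$. The $L$-functions of automorphic representations have center $1/2$. Formal variables are in boldface.

\section{Modular parametrizations and Siegel units}\label{S2}

After fixing conventions on modular curves, we define the two measures. We then state the theorems from which the results of the introduction follow.

\subsection{Modular curves}

\subsubsection{The tower}
Consider pairs $(A,\eta)$, where $A$ is an elliptic curve up to isogeny over an algebraically closed field of characteristic $0$, and $\eta:\A_f^2\to V(A)$ is an isomorphism onto the rational adelic Tate module. These are the noncuspidal points of the tower $X=\varprojlim X_U$ of compact modular curves over $\Q$. Each pair has a unique representative for which $\eta(\widehat\Z^2)$ is the integral Tate module.

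A modular form $F$ of weight $k$ assigns to $(A,\eta)$ an element of $H^0(A,\Omega^1)^{\otimes k}$, compatibly with isogenies. Let $S_k$ be the $\Q$-space of cusp forms of weight $k$ and all levels. The group $G$ acts on forms, and on functions on $X$, by $(\gamma F)(A,\eta)=F(A,\eta\gamma)$. Note that $-1$ acts on $S_k$ by $(-1)^k$.

The space $S_k\otimes\C$ is the direct sum, with multiplicity one, of the finite parts of the cuspidal representations $\pi$ of weight $k$. The Kodaira--Spencer map identifies $H^0(X,\Omega^1)$ with $S_2$. Both statements hold equivariantly up to a power of $|\det|$. We ignore this twist, which affects neither subrepresentations nor elements with $|\det|=1$.

The group $G$ permutes the geometric components of $X$ through $\det:G\to\A_f^\times/\Q_{>0}=\widehat\Z^\times$. So for a character $\chi$ of $\widehat\Z^\times$, there is a nowhere vanishing function $s_\chi\in H^0(X,\cO)\otimes\ol\Q$ with $\gamma s_\chi=\chi(\det\gamma)s_\chi$. We have $s_\chi\pi=\pi\otimes\chi$. If $\chi^2=1$, we take $s_\chi$ to be defined over $\Q$.

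For an elliptic curve $E$ over $\Q$, fix $\eta_E$ mapping $\widehat\Z^2$ onto the Tate module. Define $\rho_E:G_\Q\to\GL_2(\widehat\Z)$ by $\sigma\eta_E=\eta_E\rho_E(\sigma)$, and let $K_E$ be its image.

\subsubsection{Expansions}
Fix an isomorphism $\psi:\A_f/\widehat\Z=\Q/\Z\to\mu_\infty$. The Tate curve $\Tate(\bq)$, with multiplicative coordinate $z$, has the level structure
$$\eta_\infty(e_1)=(\psi(1/n))_n,\qquad\eta_\infty(e_2)=(\bq^{1/n})_n.$$
The expansion of $F$ is defined by $F(\Tate(\bq),\eta_\infty)=\big(\sum_rc_r(F)\bq^r\big)(dz/z)^k$. Its exponents and its coefficients have bounded denominators. We will use two standard rules.
\begin{itemize}
\item[(T1)] For $a\in\widehat\Z^\times$ and $b\in\A_f$, replacing $\eta_\infty$ by $\eta_\infty\mat ab01$ amounts to the substitution $\psi(x)\mapsto\psi(ax)$, $\bq^r\mapsto\psi(br)\bq^r$.
\item[(T2)] For $r\in\Q_{>0}$, the pair $(\Tate(\bq),\eta_\infty\mat r001)$ is isomorphic to the pair $(\Tate(\bq^{1/r}),\eta_\infty)$.
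\end{itemize}
If $b\notin\widehat\Z$ in (T1), then $\bq$ is multiplied by a root of unity. The two Tate curves are identified by the quasi-isogeny which preserves $dz/z$.

\subsubsection{A $p$-adic Eichler integral}\label{Eichler}
Let $\eta$ be a level structure on a Tate curve $\ol\Q_p^\times/q^\Z$. Choose a compatible system of powers $q^r$, $r\in\Q$, specialize $\eta_\infty$ accordingly, and write $\eta=\eta_\infty\gamma$. For $F\in S_3$, define
$$I(F,\eta)=\sum_{r>0}c_r(\gamma F)\frac{q^r}{r}\in\ol\Q_p .$$
The series converges. By (T1), its value does not depend on $\psi$ or on the powers $q^r$. For any $b\in\A_f$, it may also be computed with the system $\psi(br)q^r$ and the level structure $\eta_\infty\mat1b01$. We have $I(F,\eta\gamma)=I(\gamma F,\eta)$. If $q\in\Q_p$, then
\begin{equation}\label{galI}
\sigma I(F,\eta)=I(F,\sigma\eta),\qquad\sigma\in G_{\Q_p}.
\end{equation}

\subsection{Modular parametrizations}

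\subsubsection{Parametrizations near a cusp}
Let $E$ be an elliptic curve over $\Q$, with a nonzero invariant differential $\omega_E$. It is modular \cite{BCDT}; let $\pi_E$ be its automorphic representation. Let $\mathcal H$ be the group of morphisms $X_U\to E$ over $\Q$, for varying $U$, which send all cusps to $0$. It is torsion free. By the Manin--Drinfeld theorem, $\varphi\mapsto\varphi^*\omega_E$ identifies $\mathcal H\otimes\Q$ with a $G$-submodule $\mathcal G_E\subset S_2$ such that $\mathcal G_E\otimes\C=\pi_E$.

\begin{lem}\label{expansion}
Let $\varphi\in\mathcal H$ have level $n$. Let $k$ be a finite extension of some $\Q_\ell$ which contains $\mu_n$, and over which $E$ is a Tate curve. Then there is $u\in1+\bq^{1/n}\cO_k[[\bq^{1/n}]]$ such that $\varphi(\Tate(\bq),\eta_\infty)$ is the image of $u$ under the Tate uniformization of $E$, on the whole disc $|\bq^{1/n}|<1$.
\end{lem}
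\begin{proof}
The Tate family maps this disc analytically to the modular curve, sending $0$ to a cusp. The disc is simply connected, so the composite with $\varphi$ lifts through the covering $\mathbb G_m^{\rm an}\to E^{\rm an}$. Let $u$ be the lift with $u(0)=1$. It has no zero in the open unit disc, so its Newton polygon shows that its coefficients are integral.
\end{proof}

We call $u$ the expansion of $\varphi$.

\subsubsection{A measure on lines}\label{lines}
Suppose that $E$ has split multiplicative reduction at $p$. Then $\pi_{E,p}$ is the Steinberg representation $\mathrm{St}$, the space of locally constant functions on $\PP^1(\Q_p)$ modulo constants. Write $\mathcal H\otimes\Q=\mathrm{St}\otimes\pi^p$ over $\Q$, and fix $v\in\pi^p$. For a compact open set $B\subset\PP^1(\Q_p)$, put
$$\varphi_B=1_B\otimes v,\qquad g_B=\varphi_B^*\omega_E\in\mathcal G_E.$$
Every $B$ is a finite disjoint union of translates of $\Z_p$ by $\GL_2(\Q_p)$. So after scaling $v$, all the $\varphi_B$ lie in $\mathcal H$. They are additive in $B$, and satisfy $\varphi_{\PP^1(\Q_p)}=0$ and $\gamma\varphi_B=\varphi_{\gamma B}$ for $\gamma\in\GL_2(\Q_p)$.

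Let $M$ be prime to $p$ and such that $v$ is fixed by the principal congruence subgroup of level $M$. By (T1), the expansion of $\varphi_{\Z_p}$ over $\Q_p(\mu_{Mp})$ is a power series in $\bq^{1/M}$. Write it as $u(\bq^{1/M})$. If $n\in\Z$ and $p^n\equiv1\bmod M$, then $\mat{p^n}001\in\GL_2(\Q)$ carries $\varphi_{\Z_p}$ to $\varphi_{p^n\Z_p}$. By (T2),
\begin{equation}\label{cellphi}
\varphi_{p^n\Z_p}\ \text{ has expansion }\ u(\bq^{1/Mp^n}).
\end{equation}

\subsection{Siegel units}

\subsubsection{A measure on vectors}\label{vectors}
Let $c>1$ be prime to $6$. By \cite[Proposition 1.3]{Kat}, an elliptic curve $A$ over any base has a canonical function ${}_c\theta_A$ with divisor $c^2(0)-A[c]$, compatible with norms under isogenies of degree prime to $c$. On the Tate curve,
\begin{equation}\label{theta}
{}_c\theta(z)=\bq^{\frac{c^2-1}{12}}(-z)^{\frac{c-c^2}{2}}\frac{\Theta(z)^{c^2}}{\Theta(z^c)},\qquad
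\Theta(z)=\prod_{j\geq0}(1-\bq^jz)\prod_{j\geq1}(1-\bq^jz^{-1}).
\end{equation}

Fix a nonzero coset $Y=y^p+(\widehat\Z^p)^2$ in $(\A_f^p)^2$. Enlarge $M$ so that it kills this coset, and assume that $c\equiv1\bmod 6Mp$. Given a lattice $\Lambda\subset\Q_p^2$ and a pair $(A,\eta)$, let $A'$ be the curve isogenous to $A$ with Tate module $\eta(\Lambda\times(\widehat\Z^p)^2)$. For $y\in\Q_p^2$, the vector $\eta(y,y^p)$ defines a torsion point of $A'$ outside $A'[c]$. Let $\theta_{y+\Lambda}(A,\eta)$ and $h_{y+\Lambda}(A,\eta)$ be the values at this point of ${}_c\theta_{A'}$ and of $d\log{}_c\theta_{A'}$.

By norm compatibility, these definitions extend to all compact open sets $C\subset\Q_p^2$. We get modular units $\theta_C$, multiplicative in $C$, and modular forms $h_C$ of weight $1$, additive in $C$. Both are defined over $\Q$ and are equivariant for $\GL_2(\Q_p)$.

\subsubsection{Eisenstein series}
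Let $\mathcal S_0$ be the space of $\Q$-valued Schwartz functions on $\A_f^2$ which vanish at $y$ whenever $y_p=0$ or $y^p=0$. For $\Phi\in\mathcal S_0$ and a complex pair $(A,\eta)$, Hecke's Eisenstein series of weight $1$ is
$$\Eis(\Phi)(A,\eta)=\sum_{0\neq l\in H_1(A,\Q)}\Phi(\eta^{-1}l)\,\frac{\omega}{\int_l\omega}\,\Big|\int_l\omega\Big|^{-s}\ \bigg|_{s=0},$$
where $\omega$ is any nonzero invariant differential. The map $\Eis$ is $G$-equivariant, and dilating $\Phi$ by a rational number multiplies $\Eis(\Phi)$ by a nonzero rational number.

Up to a constant, ${}_c\theta$ is $\sigma(w)^{c^2}/\sigma(cw)$ in terms of the Weierstrass $\sigma$-function. So $h_C=c^2\Eis(1_{C\times Y})-c\Eis(1_{cC\times Y})$. Given $C$, we can choose $c$ so close to $1$ in $\Z_p$ that $cC=C$. Then
\begin{equation}\label{hEis}
h_C=(c^2-c)\Eis(1_{C\times Y}).
\end{equation}
Every element of $\mathcal S_0$ is a linear combination of rational dilates of functions $1_{C\times Y}$ with $C\subset\Z_p^2-\{0\}$. In particular, $\Eis(\Phi)$ is defined over $\Q$.

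\subsection{Reciprocity and vanishing}

Let $E$ be an elliptic curve over $\Q$, and let $p$ be a prime with $v_p(j(E))<0$. Let
$$W_E\subset S_3$$
be the span of the products $g\cdot\Eis(\Phi)$ with $g\in\mathcal G_E$ and $\Phi\in\mathcal S_0$. It is a $G$-submodule. Fix an embedding $\ol\Q\subset\ol\Q_p$, and an isomorphism of $E$ with a Tate curve over $\ol\Q_p$.

\begin{thm}\label{recip}
If $F\in W_E$ is fixed by $K_E$, then $I(F,\eta_E)=0$.
\end{thm}

The proof is completed in \S\ref{pfrecip}. We use it in \S\ref{pfgeneral} to prove the following result.

\begin{thm}\label{general}
Let $\pi$ be a cuspidal representation of weight $3$, let $K\subset\GL_2(\widehat\Z)$ be an open subgroup, and let $\alpha$ be a character of $K$ which occurs in $\pi$. There is an integer $D\geq1$ with the following property. Let $E$ be an elliptic curve over $\Q$ with $K_E\subset K$ and $D\cdot j(E)\notin\Z$. Let $\chi$ be the character of $\widehat\Z^\times$ such that $\chi\circ\det\rho_E=\alpha^{-1}\circ\rho_E$. Then
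$$L\big(1/2,(\pi\otimes\chi)\times\pi_E\big)=0.$$
\end{thm}

\begin{rmk}
The character $\chi$ exists by the Kronecker--Weber theorem, and is trivial if $\alpha$ is. If $X_K$ has positive genus or at least three cusps, then by Siegel's theorem the condition on $j(E)$ excludes only finitely many $j$-invariants.
\end{rmk}

\section{Brauer classes and Hilbert reciprocity}\label{S3}

In this section we prove Theorem \ref{recip}. After two reductions, we construct a Brauer class in \S\ref{class}. Its local invariants are computed in \S\ref{away} and \S\ref{atp}, the latter by means of the explicit reciprocity law of \S\ref{erl}.

\subsection{Two reductions}

\subsubsection{Twisting}
Choose $\chi$ with $\chi^2=1$ such that the twist $E'$ of $E$ by $\chi$ has split multiplicative reduction at $p$. Transport $\eta_E$ to $E'$ by an isomorphism over $\ol\Q$. Then $\rho_{E'}(\sigma)=\chi(\det\rho_E(\sigma))\rho_E(\sigma)$. Moreover $\mathcal G_{E'}=s_\chi\mathcal G_E$, so $W_{E'}=s_\chi W_E$. Since $-1$ acts on $S_3$ by $-1$, a form $F$ is fixed by $K_E$ if and only if $s_\chi F$ is fixed by $K_{E'}$. Finally, $I(s_\chi F,\eta_E)$ is a nonzero multiple of $I(F,\eta_E)$.

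So for the rest of this section, we assume that $E$ is a Tate curve over $\Q_p$. Write $dz/z=\kappa\,\omega_E$ on $E$, with $\kappa\in\Q_p^\times$.

\subsubsection{Transversal sets}
Call compact open sets $B\subset\PP^1(\Q_p)$ and $C\subset\Q_p^2-\{0\}$ \emph{transversal} if no vector of $C$ lies on a line of $B$.

\begin{lem}\label{span}
The space $W_E$ is spanned by the products $g_Bh_C$, where $B$ and $C\subset\Z_p^2$ are transversal, and $v,Y,c$ vary.
\end{lem}
\begin{proof}
Without transversality, this follows from \eqref{hEis}. By cutting $C$ into two pieces, we may assume that the lines meeting $C$ all lie in $B$, or all lie outside $B$. In the first case, use $g_B=-g_{\PP^1(\Q_p)-B}$.
\end{proof}

\subsection{A Brauer class}\label{class}

Fix $v,Y,c$, and transversal sets $B,C$. Let $k$ be a field of characteristic $0$. Let $\eta$ be a level structure on $E_{\ol k}$ which is integral away from $p$, and let $\rho:G_k\to G$ be the associated representation. We always take $k$ so large that $\rho(G_k)$ fixes $v$, $Y$, $B$ and $C$. Put $b=(E,\eta)$.

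Let $\mathfrak B$ and $\mathfrak C$ be $G_k$-stable finite partitions of $B$ and $C$ into compact open sets. We have $\sigma\varphi_{B'}(b)=\varphi_{\rho(\sigma)B'}(b)$, and similarly for $\theta$. So
$$(\varphi_{B'}(b))_{B'\in\mathfrak B}\in E(\ol k)^{\mathfrak B},\qquad(\theta_{C'}(b))_{C'\in\mathfrak C}\in(\ol k^\times)^{\mathfrak C}$$
are $G_k$-invariant. They have Kummer classes in $H^1(k,E[p^m]^{\mathfrak B})$ and $H^1(k,\mu_{p^m}^{\mathfrak C})$.

For $x\in B$ and $y\in C$, let $\lambda_{x,y}$ be the linear form on $\Q_p^2$ which vanishes on the line $x$ and takes the value $1$ at $y$. Regard it as a form on $V_p(E)$ via $\eta$. It is continuous in $(x,y)$, and $\lambda_{\gamma x,\gamma y}\circ\gamma=\lambda_{x,y}$. Choose $e$ such that every $p^e\lambda_{x,y}$ is integral on $T_p(E)$. Then choose the partitions so fine that $p^e\lambda_{x,y}\bmod p^m$ has a constant value $\lambda_{B',C'}$ on each $B'\times C'$. The pairing
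$$E[p^m]^{\mathfrak B}\times\mu_{p^m}^{\mathfrak C}\to\mu_{p^m},\qquad\big((P_{B'}),(\zeta_{C'})\big)\mapsto\prod_{B',C'}\zeta_{C'}^{\lambda_{B',C'}(P_{B'})}$$
is $G_k$-equivariant. Let
$$\beta_m\in H^2(k,\mu_{p^m})$$
be the cup product of the two Kummer classes. The pairing for finer partitions factors through the summation maps. So by the additivity of $\varphi$ and $\theta$, the class $\beta_m$ does not depend on the partitions, and the classes $\beta_m$ are compatible as $m$ varies.

If $k$ is a non-archimedean local field, then $H^2(k,\mu_{p^m})=\Z/p^m$, and we define
$$\inv_k(B,C)=p^{-e}\varprojlim_m\beta_m\in\Q_p.$$
This number does not depend on $e$. It is additive in $B$ and in $C$, and is multiplied by $[k':k]$ under a finite extension $k'/k$. It does not change if we replace $\eta$ by $\eta\gamma$ and $(v,Y,B,C)$ by its translate under $\gamma^{-1}$, where $\gamma\in\GL_2(\Q_p)\times\GL_2(\widehat\Z^p)$.

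\subsection{Local invariants I}\label{away}

\begin{prop}\label{zero}
If $k$ is a finite extension of $\Q_\ell$ with $\ell\neq p$, then $\inv_k(B,C)=0$.
\end{prop}
\begin{proof}
We may enlarge $k$ so that $E$ has good or split multiplicative reduction.

In the multiplicative case, Lemma \ref{expansion}, applied to translates of the $\varphi_{B'}$, shows that all $\varphi_{B'}(b)$ lie in the subgroup $1+\mathfrak m_{\ol k}$ of $E(\ol k)$. This subgroup is uniquely $p$-divisible. So the first Kummer class is zero.

In the case of good reduction, inertia acts trivially on $V_p(E)$, hence on $\mathfrak B$ and $\mathfrak C$. So $\varphi_{B'}(b)$ and $\theta_{C'}(b)$ are defined over $k^{\rm ur}$. Since $0\notin C$, the torsion points defining $\theta_{C'}(b)$ have order divisible by $p$. Their reductions are therefore not killed by $c$, and $\theta_{C'}(b)$ is a unit. The groups $E(k^{\rm ur})$ and $\cO_{k^{\rm ur}}^\times$ are $p$-divisible. Thus both Kummer classes are unramified, and their cup product is zero.
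\end{proof}

\subsection{An explicit reciprocity law}\label{erl}

Let $L$ be a finite extension of $\Q_p$ containing a root of unity $\zeta$ of order $p^m$. Use $\zeta$ to identify $\mu_{p^m}^{\otimes2}$ with $\mu_{p^m}$. The cup product of Kummer classes then gives the additive Hilbert symbol
$$[\ \cdot\ ]_L:K_2(L)\to\Z/p^m .$$
It is compatible with norms on $K_2$. We use two facts about it.

The first is a theorem of Kurihara \cite{Kur}, \cite[\S9.1]{Kur2}. There is a homomorphism
\begin{equation}\label{Kuri}
\Omega^1_{\cO_L/\Z_p}\to\varprojlim_nK_2(L)/p^n,\qquad x\,d\log y\mapsto\{\exp(p^2x),y\}
\end{equation}
for $x\in\cO_L$ and $y\in\cO_L^\times$.

The second is the formula of Artin and Hasse. For $x\in p^2\cO_L$, the norm residue symbol of $\exp x$ acts on $\mu_{p^\infty}$ by $\exp(\pm\Tr_{L/\Q_p}x)$. Hence $\Tr_{L/\Q_p}x\in p^m\Z_p$, and
\begin{equation}\label{AH}
[\exp x,\zeta]_L\equiv\epsilon\,p^{-m}\Tr_{L/\Q_p}x\pmod{p^{m-1}}.
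\end{equation}
Here $\epsilon=\pm1$ depends only on sign conventions.

Now let $k$ be a finite extension of $\Q_p$ containing $\mu_{p^2}$, and put
$$R=\cO_k[[\bz-1,\bt]],\qquad\partial=\bt\frac{\partial}{\partial\bt},\qquad\partial'=\bz\frac{\partial}{\partial\bz}.$$
For $\xi\in K_2(R)$, define $H_\xi$ by $d\log\xi=H_\xi\,d\log\bt\wedge d\log\bz$. That is,
$$H_{\{\alpha,\beta\}}=\partial\log\alpha\cdot\partial'\log\beta-\partial'\log\alpha\cdot\partial\log\beta .$$
For a series $H=\sum_{j\geq1}H_j\bt^j$ and $t\in\mathfrak m_k$, put $\int_0^tH=\sum_jH_jt^j/j$.

\begin{lem}\label{explicit}
Fix $t\in\mathfrak m_k$. There is an integer $s$, depending only on $k$ and $t$, with the following property. Let $\zeta\notin k$ have order $p^m$, and let $\xi\in K_2(R)$ have trivial image in $K_2(R/\bt R)$. Then $H_\xi\in\bt R$, and
$$p^s[\xi(t,\zeta)]_{k(\zeta)}\equiv\epsilon\,p^{s-m}\Tr_{k(\zeta)/\Q_p}\int_0^tH_\xi(\bt,\zeta)\pmod{p^m}.$$
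\end{lem}
\begin{proof}
The group $K_2$ of a local ring is generated by Steinberg symbols \cite{DS}. Every unit of $R$ is the product of a unit of $\cO_k[[\bz-1]]$ and an element of $1+\bt R$. So we may assume that $\xi=\{\alpha,\beta\}$ with $\alpha\in1+\bt R$ and $\beta\in R^\times$. Then $H_\xi\in\bt R$. Integration by parts gives
\begin{equation}\label{parts}
\int_0^tH_\xi=(\log\alpha\cdot\partial'\log\beta)(t,\bz)-\partial'J,\qquad J=\int_0^t\log\alpha\cdot\partial\log\beta .
\end{equation}
The coefficient of $\bt^j$ in $\log\alpha$ lies in $j^{-1}\cO_k[[\bz-1]]$. So there is $s_0$, depending only on $t$, such that $\log\alpha(t,\bz)$ and $J$ lie in $p^{-s_0}\cO_k[[\bz-1]]$.

Put $L=k(\zeta)$, and evaluate $\alpha$ and $\beta$ at $(t,\zeta)$. In $\Omega^1_{\cO_L/\Z_p}$, the difference
$$d\log\beta-(\partial'\log\beta)\,d\log\zeta$$
lies in $\cO_L\cdot d\cO_k$. So it is killed by a power of $p$ depending only on $k$. Take $s$ large in terms of $k$ and $t$. Then $\alpha^{p^{s-1}}=\exp(p^{s-1}\log\alpha)$, and \eqref{Kuri} gives
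$$p^{s-1}[\alpha,\beta]_L=\big[\exp(p^{s-1}\log\alpha\cdot\partial'\log\beta),\zeta\big]_L .$$
By \eqref{AH},
$$p^s[\alpha,\beta]_L\equiv\epsilon\,p^{s-m}\Tr_{L/\Q_p}(\log\alpha\cdot\partial'\log\beta)\pmod{p^m}.$$

It remains to show that $\partial'J$ in \eqref{parts} does not contribute. Let $p^{m_0}$ be the order of $\mu_{p^\infty}(k)$, so that $[L:k]=p^{m-m_0}$. The trace $\Tr_{L/k}(j\zeta^j)$ is zero unless $[L:k]$ divides $j$, and it is then divisible by $[L:k]^2$. By linearity and continuity,
$$\Tr_{L/k}(\partial'J(\zeta))\in p^{2m-2m_0-s_0}\cO_k .$$
So it suffices to take $s\geq s_0+2m_0$.
\end{proof}

\subsection{Local invariants II}\label{atp}

\begin{prop}\label{local}
Let $k$ be a finite extension of $\Q_p$. Suppose that $\eta$ is integral and that $C\subset\Z_p^2$. Then $I(g_Bh_C,\eta)\in k$, and
\begin{equation}\label{localeq}
\inv_k(B,C)=\epsilon\kappa\Tr_{k/\Q_p}I(g_Bh_C,\eta).
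\end{equation}
\end{prop}

The first assertion follows from \eqref{galI}. We prove \eqref{localeq} in five steps:
\begin{itemize}
\item[(1)] pass from $E$ to $\mathbb G_m$;
\item[(2)] remove a neighborhood of $\infty$ from $B$;
\item[(3)] shrink $B$ and $C$ until the Galois action is explicit;
\item[(4)] write the invariant as a sum of Hilbert symbols;
\item[(5)] lift these symbols to $K_2(R)$ and apply Lemma \ref{explicit}.
\end{itemize}
Both sides of \eqref{localeq} are additive in $B$ and $C$, and are multiplied by the degree under an extension of $k$. So we may enlarge $k$ and subdivide $B$ and $C$ freely.

\subsubsection{Passage to $\mathbb G_m$}
After translating the data by $\GL_2(\widehat\Z)$, we may assume that $\eta=\eta_\infty$. Then $\rho$ takes values in the matrices $\mat**01$. Its $p$-component $\rho_p$ has open image in this group of matrices over $\Q_p$, by Kummer theory, since $v_p(q)>0$. Enlarge $k$ so that $\mu_{p^2}\subset k$ and $\rho\equiv1\bmod M$.

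By Lemma \ref{expansion}, the points $\varphi_{B'}(b)$ lie in $1+\mathfrak m_{\ol k}\subset E(\ol k)$. So their Kummer class comes from $\mu_{p^m}\subset E[p^m]$. Thus the construction of \S\ref{class} may be carried out with $\mathbb G_m$ in place of $E$. It then involves only the restriction of $\lambda_{x,y}$ to $\Z_p(1)=\Z_pe_1$, which is given by
\begin{equation}\label{kernel}
\lambda_{x,y}(e_1)=\frac1{y_1-xy_2},\qquad\lambda_{\infty,y}(e_1)=0.
\end{equation}

\subsubsection{A neighborhood of $\infty$}
Suppose that $\infty\in B$. Then $|y_2|$ is bounded below on $C$. For large $n$, the set $B_n=\PP^1(\Q_p)-p^{-n}\Z_p$ is $G_k$-stable and contained in $B$. The function \eqref{kernel} tends to zero uniformly on $B_n\times C$. So $\inv_k(B_n,C)\to0$.

If $p^n\equiv1\bmod M$, then $\varphi_{B_n}$ has expansion $u(\bq^{p^n/M})^{-1}$ by \eqref{cellphi}. So the coefficients of $\kappa g_{B_n}$ are divisible by $p^n$, and $I(g_{B_n}h_C,\eta)\to0$. Hence it suffices to prove \eqref{localeq} for $B-B_n$. We assume from now on that $B\subset\Q_p$.

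\subsubsection{Small sets}
Cut $B$ into balls $x+p^a\Z_p$. For the ball with center $x$, replace $q^r$ by $\psi(xr)q^r$, as allowed in \S\ref{Eichler}. This moves the ball to $p^a\Z_p$, moves $C$ to $\mat1{-x}01C$, and conjugates $\rho_p$. It does not change $e_1$.

The centers $x$ stay in a compact set. So only finitely many translates of $C$ occur, and the conjugates of $\rho_p(G_k)$ contain a common open subgroup. By transversality, the first coordinate does not vanish on these translates. Taking $a$ large, cutting $C$, and enlarging $k$, we are reduced to the following situation:
$$B=p^a\Z_p,\qquad C=y+p^a\Z_p^2,\qquad y_2\in\Z_p,\qquad\delta:=v_p(y_1)\leq a-2,$$
$$\rho_p(G_k)=\left\{\mat\nu\tau01:\nu\equiv1\bmod p^{a-\delta},\ \tau\equiv0\bmod p^a\right\}.$$
In particular, $t=q^{1/Mp^a}$ lies in $k$. From now on, $k$ and $t$ are fixed.

\subsubsection{Hilbert symbols}
Let $n>a$ with $p^n\equiv1\bmod M$. Put
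$$m=n-\delta,\qquad d=p^{n-a},\qquad w=q^{1/Mp^n},\qquad\zeta=\psi(y_1/p^n).$$
Then $w^d=t$, the root of unity $\zeta$ has order $p^m$, and $L=k(w,\zeta)$ has degree $d^2$ over $k$.

Partition $B$ and $C$ into cosets of $p^n\Z_p$ and $p^n\Z_p^2$. By \eqref{kernel}, $p^\delta\lambda(e_1)$ is integral on $B\times C$, and is constant modulo $p^m$ on each product of cosets. The group $G_k$ has $d$ orbits on $\mathfrak B\times\mathfrak C$. They are represented by the pairs
$$B_0=p^n\Z_p,\qquad C_i=(y_1,i)+p^n\Z_p^2,$$
where $0\leq i<p^n$ and $i\equiv y_2\bmod p^a$. Each of these pairs has stabilizer $G_L$.

On $B_0\times C_i$, the form $p^\delta\lambda$ sends $\zeta\in\mu_{p^m}$ to $1\in\Z/p^m$. By Shapiro's lemma, the cup product is a sum of corestrictions from $L$. Corestriction preserves invariants. Hence
\begin{equation}\label{symbols}
p^\delta\inv_k(B,C)\equiv\sum_i\big[\varphi_{B_0}(b),\theta_{C_i}(b)\big]_L\pmod{p^m}.
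\end{equation}

We make the entries explicit. Put $\bw=\bq^{1/Mp^n}$ and $\bt=\bw^d$. By \eqref{cellphi}, $\varphi_{B_0}(b)=u(w)$. The curve $A'$ attached to the lattice $p^n\Z_p^2$ is identified with the Tate curve by the quasi-isogeny $p^{-n}$. Write $y^p\equiv(a_1/M,a_2/M)$ with $a_1,a_2\in\Z$. Then $\theta_{C_i}(b)=\vartheta_i(w,\zeta)$, where
$$\vartheta_i(\bw,\bz)={}_c\theta\big(\bz\,\psi(a_1/M)\,\bq^{i/p^n+a_2/M}\big).$$
Since $\partial=Mp^a\,\bq\,\partial/\partial\bq$, we have the following identities of expansions:
\begin{equation}\label{dlogs}
\partial\log u(\bw)=Mp^a\kappa\,g_{B_0},\qquad(\partial'\log\vartheta_i)(\bw,\zeta)=p^nh_{C_i}.
\end{equation}

\subsubsection{Conclusion}
Let $R'=\cO_k[[\bz-1,\bw]]$, which is free of rank $d$ over $R$. We claim that
$$\vartheta_i=\bw^{e(i)}\vartheta_i',\qquad e(i)\in\Z,\quad\vartheta_i'\in R'^\times.$$
This is clear for the factors of \eqref{theta} in which the exponent of $\bw$ is nonzero. The exponent can vanish only if $M\mid a_2$. Then $\psi(a_1/M)\neq1$ has order prime to $p$ and to $c$, so the factor is a unit. This proves the claim.

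The symbol $[u(w),w]_L$, regarded as a root of unity, is fixed by $\Gal(L/k(w))$. So it is killed by $p^{a-\delta}$. Put
$$\xi_i=N_{R'/R}\{u(\bw),\vartheta_i'\}\in K_2(R).$$
The norm commutes with base change. So $[\xi_i(t,\zeta)]_{k(\zeta)}=[u(w),\vartheta_i'(w,\zeta)]_L$. Modulo $\bt$, the filtration by powers of $\bw$ shows that the norm is $d$ times evaluation at $\bw=0$. Since $u(0)=1$, the image of $\xi_i$ in $K_2(R/\bt R)$ is trivial.

After adjoining $\bw$ and $\mu_d$, the norm becomes the sum of the conjugates. As $u$ does not involve $\bz$, we get
$$H_{\xi_i}=\sum_{\varrho\in\mu_d}(\partial\log u\cdot\partial'\log\vartheta_i)(\varrho\bw,\bz).$$
Now put $\bz=\zeta$ and take the trace to $k$ coefficientwise. By (T1) and \eqref{dlogs}, the $d^2$ resulting terms are the expansions of $Mp^{a+n}\kappa\,g_{B'}h_{C'}$, where $(B',C')$ runs over the orbit of $(B_0,C_i)$. Summing over $i$ and using additivity, we get
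$$\sum_i\Tr_{k(\zeta)/k}H_{\xi_i}(\bt,\zeta)=Mp^{a+n}\kappa\,g_Bh_C .$$
Since $\bq=\bt^{Mp^a}$, applying $\int_0^t$ to the right hand side gives $p^n\kappa\,I(g_Bh_C,\eta)$.

Choose $s\geq a-\delta$ as in Lemma \ref{explicit}. It does not depend on $n$. By \eqref{symbols}, the lemma, and $n-m=\delta$, we have
$$p^{s+\delta}\inv_k(B,C)\equiv\epsilon\,p^{s+\delta}\kappa\Tr_{k/\Q_p}I(g_Bh_C,\eta)\pmod{p^{n-\delta}}.$$
Letting $n\to\infty$ proves Proposition \ref{local}.\qed

\subsection{Proof of Theorem \ref{recip}}\label{pfrecip}

Let $F=g_Bh_C$ be as in Lemma \ref{span}. Choose a totally imaginary finite Galois extension $k/\Q$ such that $\rho_E(G_k)$ fixes $v,Y,B,C$. The local invariants of each $\beta_m\in H^2(k,\mu_{p^m})$ sum to zero. By Proposition \ref{zero},
$$\sum_{\mathfrak p\mid p}\inv_{k_{\mathfrak p}}(B,C)=0.$$
By Proposition \ref{local} and \eqref{galI}, the left hand side is a sum over the embeddings of $k$ into $\ol\Q_p$. It equals
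$$\epsilon\kappa\sum_{\sigma\in\Gal(k/\Q)}I(F,\sigma\eta_E)=\epsilon\kappa\,I\Big(\sum_{\sigma}\rho_E(\sigma)F,\ \eta_E\Big).$$
So $I(\cdot,\eta_E)$ vanishes on the $K_E$-average of $F$. By Lemma \ref{span}, these averages span the $K_E$-invariants of $W_E$.\qed

\section{Central values}\label{S4}

We first show that a nonzero central value forces a representation to lie in $W_E\otimes\C$. Each vanishing theorem is then proved by finding a vector whose Eichler integral is not zero.

\subsection{Integral representation of the $L$-function}

\begin{prop}\label{RS}
Let $\pi\subset S_3\otimes\C$ be irreducible. If $L(1/2,\pi\times\pi_E)\neq0$, then $\pi\subset W_E\otimes\C$.
\end{prop}
\begin{proof}
By multiplicity one, it suffices to find $g\in\pi_E$, $f\in\pi$ and $\Phi\in\mathcal S_0$ such that the Petersson product of $g\cdot\Eis(\Phi)$ and $f$ is nonzero.

Only the component of $\Eis(\Phi)$ with the central character of $\pi$ contributes. Up to a nonzero constant, it is the value at $s=1/2$ of the adelic Eisenstein series attached to this character, to $\Phi$, and to the Gaussian of weight $1$ at infinity. Let $S$ be a finite set of primes containing $p$, at least one other prime, and the primes where $\pi$ or $\pi_E$ is ramified. Take pure tensors, unramified outside $S$. By the Rankin--Selberg method \cite[\S19]{Jac}, the Petersson product is a nonzero multiple of the value at $s=1/2$ of
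$$L^S(s,\pi^\vee\times\pi_E)\,\Psi_\infty(s)\prod_{\ell\in S}\Psi_\ell(s),$$
where the $\Psi$'s are the local zeta integrals.

The factor $\Psi_\infty$ is a product of exponentials and Gamma functions, finite and nonzero at $1/2$. For $\ell\in S$, choose both local vectors to be $1_{\Z_\ell^\times}$ in the Kirillov models. Let $\Phi_\ell$ be the characteristic function of a small neighborhood of the nonzero base vector used in the zeta integral. Then $\Psi_\ell$ is a nonzero constant, and $\Phi\in\mathcal S_0$.

Both representations are tempered, so the local $L$-factors at $S$ are finite at $1/2$. Finally, $L(1/2,\pi^\vee\times\pi_E)$ is the complex conjugate of $L(1/2,\pi\times\pi_E)$. So the product is nonzero.
\end{proof}

\subsection{Proofs of Theorem \ref{general} and Theorem \ref{isog}}\label{pfgeneral}

\begin{proof}[Proof of Theorem \ref{general}]
We may assume that $\det K=\widehat\Z^\times$, since otherwise there is no $E$ to consider. Fix a nonzero $F\in\pi\cap(S_3\otimes\ol\Q)$ on which $K$ acts by $\alpha$, and let $N$ be a level for $F$. As $K$ permutes the geometric components of $X$ transitively, each of the finitely many forms $\gamma F$, $\gamma\in\GL_2(\widehat\Z)$, has a nonzero expansion
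$$\sum_{n\geq n_0}c_n\bq^{n/N},\qquad c_{n_0}\neq0.$$
The coefficients have bounded denominators. So there are integers $a_p\geq0$, zero for almost all $p$, such that $v_p(c_n/c_{n_0})\geq-a_p$ for all $n$, all $\gamma$, and all embeddings of $\ol\Q$ into $\ol\Q_p$.

Let $e=-v_p(j(E))=v_p(q)\geq1$. In the series $I(F,\eta_E)$, the ratio of the term of index $n$ to the first term has valuation at least
\begin{equation}\label{dominate}
(n-n_0)e/N-a_p-v_p(n).
\end{equation}
There is an integer $e_p\geq0$ such that \eqref{dominate} is positive for all $n>n_0$ and all $\gamma$ once $e>e_p$. We may take $e_p=0$ if $a_p=0$ and $p$ exceeds $2N$ and every $2n_0$. Indeed, if $p\mid n$, then $(n-n_0)/N>n/p\geq v_p(n)$. Put $D=\prod_pp^{e_p}$.

If $D\cdot j(E)\notin\Z$, choose $p$ with $e>e_p$. Then $I(F,\eta_E)\neq0$, and so $I(s_\chi F,\eta_E)\neq0$. The form $s_\chi F\in\pi\otimes\chi$ is fixed by $K_E$. By Theorem \ref{recip}, it does not lie in $W_E\otimes\ol\Q$. Now apply Proposition \ref{RS}.
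\end{proof}

\begin{proof}[Proof of Theorem \ref{isog}]
Let $K$ consist of the matrices which are upper triangular modulo $N$. Choose $\eta_E$ so that $K_E\subset K$ and the upper left entry of $\rho_E$ is $\xi$ modulo $N$. In the representation $\pi$ generated by the conjugate newform $\ol f$, the element $\mat abcd\in K$ acts on the new vector by $\varepsilon(d)$. Apply Theorem \ref{general} to this character. Then $\pi\otimes\chi$ is generated by
$$\ol f\otimes\varepsilon\cdot(\varepsilon\circ\xi)^{-1}=f\otimes(\varepsilon\circ\xi)^{-1}.$$

It remains to see that $X_0(N)$ has only finitely many rational points with $Dj\in\Z$. If the genus is positive or there are at least three cusps, this is Siegel's theorem. Otherwise $N$ is prime, and $j=P(x)/x$ for a coordinate $x$ and a monic $P\in\Z[x]$ of degree $N+1$ with $P(0)\neq0$. The rational root test for $DP(x)-(Dj)x$ leaves finitely many $x$.
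\end{proof}

\subsection{Proof of Theorem \ref{main}}

Replacing the torsion point by a multiple, we may assume that $f$ has level $N$. There are no cusp forms of weight $3$ on $\Gamma_1(N)$ for $N\leq6$. So $N\in\{7,8,9,10,12\}$ by \cite{Maz1}.

We use the smooth model of $X_1(N)$ over $\Z[1/N]$ \cite{DR}. It has genus $0$, and its cusps are \'etale over the base. Cusp forms of weight $3$ are the sections of $\mathcal L=\omega^{3}(-\text{cusps})$. The numbers of cusps are $6,6,8,8,10$, and $\omega^2\simeq\Omega^1(\text{cusps})$. So $\mathcal L$ has degree $0,0,1,1,2$ respectively.

\subsubsection{Choice of $p$}
We choose $p\nmid N$ with $v_p(j(E))<0$. The affine curve $Y_1(N)$ is finite over the $j$-line. So if $p\nmid N$ and $v_p(j(E))\geq0$, our point is $p$-integral on $Y_1(N)$, and some elliptic curve over $\mathbb F_p$ has a point of order $N$. Hasse's bound excludes this for
$$(N,p)=(8,3),\ (9,2),\ (10,3),\ (12,5).$$
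We take these primes.

For $N=7$, we claim that there is a suitable $p\nmid14$. The curve $Y_1(7)$ has a coordinate $x$ such that $x$, $x-1$ and $x^3-8x^2+5x+1$ are units \cite{Kub}. If the claim fails, their values are units of $\Z[1/14]$. The only solutions of $2^a-7^b=\pm1$ are $2-1=1$ and $8-7=1$, as one sees modulo $3$ and $16$. So $x$ lies in one of the sets
$$\{2,-1,1/2\},\qquad\{8,-1/7,7/8\},\qquad\{-7,1/8,8/7\}.$$
The numerator of the cubic is then $\pm13$, $\pm41$ or $\pm769$ respectively, a contradiction.

\subsubsection{A rational subspace}
Suppose that $L(2,f\times E)\neq0$. Let $K$ be the stabilizer of $e_1\bmod N$ in $\GL_2(\widehat\Z)$, and choose $\eta_E$ so that $K_E\subset K$. The representation generated by $f$ has nonzero $K$-invariants, since its contragredient has conductor $N$. By Proposition \ref{RS},
$$\mathcal V=W_E^K\subset H^0(X_1(N)_\Q,\mathcal L)$$
is a nonzero $\Q$-subspace. It is stable under the Hecke and diamond operators.

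If $N\leq10$, then $\mathcal V$ is the whole space. For $N=7,8$, that space has dimension $1$. For $N=10$, it has dimension $2$, and $\langle3\rangle^2=-1$. For $N=9$, it has dimension $2$, and $\langle2\rangle^3=-1$. The operator $\langle2\rangle$ is not scalar, since it acts nontrivially on the curve and $\mathcal L$ is very ample. So its eigenvalues are primitive sixth roots of unity.

If $N=12$, then $\langle5\rangle$ is a nontrivial involution of the curve. Its eigenspaces on $H^0(\mathcal L)$ have dimensions $1$ and $2$. They are the spaces of forms for the two odd characters modulo $12$, and all these forms are new. For the character of conductor $4$, we have $U_3^2=-3$ by \cite[Theorem 3]{Li}. So that eigenspace has dimension $2$ and is irreducible over $\Q$. Hence $\mathcal V$ contains one of the two eigenspaces.

\subsubsection{Conclusion}
Let $\cO$ be the ring of integers of a sufficiently large unramified extension of $\Q_p$. Our point reduces to a cusp modulo $p$. The completion of $X_1(N)_\cO$ along that cusp is $\cO[[\bt]]$, where $\bt$ is a root of $\bq$. So our point has a parameter $t\in p\cO$, $t\neq0$. For a form $F$ with expansion $\sum c_n\bt^n$ at this cusp, $I(F,\eta_E)$ is a nonzero multiple of
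\begin{equation}\label{last}
\sum_{n\geq1}c_nt^n/n.
\end{equation}
We find $F\in\mathcal V\otimes\cO$, with all $c_n\in\cO$, for which one term of \eqref{last} dominates.

For $N=7,8,10$, the prime $p$ is odd and $\mathcal L$ is generated by its global sections. So we can take $c_1=1$. The first term dominates, as $n-1>v_p(n)$ for $n\geq2$.

For $N=9$, we have $p=2$ and $\deg\mathcal L=1$. So we can take $c_1=1$ and $c_2=0$. The first term dominates, as $n-1>v_2(n)$ for $n\geq3$.

For $N=12$, we have $p=5$. Choose homogeneous coordinates $x,y$ over $\cO$ which diagonalize $\langle5\rangle$. The eigenspaces are spanned by $x^2,y^2$ and by $xy$. The first contains a form with $c_1=1$. For the second, recall that distinct cusps remain distinct modulo $p$. So our cusp is either disjoint from the fixed locus $xy=0$, or is a component of it. Thus we can take $c_1=1$, or else $c_1=0$ and $c_2=1$. The first nonzero term dominates, as $n-2>v_5(n)$ for $n\geq3$.

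In every case $I(F,\eta_E)\neq0$. This contradicts Theorem \ref{recip}, and proves Theorem \ref{main}.\qed

\begin{rmk}
Here is a numerical instance. The curve $y^2+xy=x^3-45x+81$ has conductor $66$ and a point of order $10$. Let $g$ be its newform. Let $\varepsilon$ be the character modulo $5$ with $\varepsilon(2)=i$, and let $h=c_0+\sum_n\sum_{d\mid n}\varepsilon(d)q^n$, where $c_0=(3+i)/10$. By Theorem \ref{main}, the trace of $g(\tau)h(33\tau)$ to level $10$ vanishes. Its first coefficient is the sum over $d\mid33$ of $\mu(d)\ol\varepsilon(d)/d$ times the $d$-th coefficient of $g(\tau)h(33\tau/d)$. Indeed, this sum is
$$c_0-\frac i3c_0-\frac1{11}(c_0-2-5i)+\frac i{33}(c_0-15+16i)=0.$$
\end{rmk}

\subsection{Proof of Corollary \ref{GL4}}

Let $\pi$ be generated by a newform of weight $3$ and level $10$. Its central character $\omega$ is odd and unramified at $2$. So $\pi_2$ is special, and $\pi$ is not dihedral. Let $E$ have a rational point of order $10$. Then $v_3(j(E))<0$, so $\pi_E$ is not dihedral either. Since their weights differ, $\pi$ and $\pi_E$ are not twists of each other. By Ramakrishnan \cite{Ram}, $\Pi=\pi\boxtimes\pi_E$ is cuspidal on $\GL_4$. By Theorem \ref{main}, $L(1/2,\Pi)=0$.

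We have $\Pi^\vee\simeq\Pi\otimes\omega^{-1}$. If $\Pi\otimes\mu$ were self-dual, then $\Pi\simeq\Pi\otimes\nu$ with $\nu=\omega\mu^2$. The character $\nu$ is odd, hence nontrivial. Up to finitely many Euler factors, $L(s,\Pi^\vee\times\Pi\otimes\nu)$ equals
$$L(s,\nu)\,L(s,\Ad\pi\otimes\nu)\,L(s,\Ad\pi_E\otimes\nu)\,L(s,\Ad\pi\times\Ad\pi_E\otimes\nu).$$
The two adjoint lifts are cuspidal \cite{GJ}, and their archimedean components are not twists of each other. So this product has no pole at $s=1$, a contradiction.

Finally, $X_1(10)$ is a rational curve with a rational cusp. For any prime $\ell>5$, it therefore has a noncuspidal rational point with $v_\ell(j)<0$. Every twist of the corresponding $\Pi$ is ramified at $\ell$. So there are infinitely many $\Pi$ up to twist.\qed

\begin{thebibliography}{BCDT}
\bibitem[Bei]{Bei} A. Beilinson, \emph{Height pairing between algebraic cycles}, Lecture Notes in Math. 1289, Springer, 1987.
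\bibitem[BDP]{BDP} M. Bertolini, H. Darmon and K. Prasanna, \emph{Generalized Heegner cycles and $p$-adic Rankin $L$-series}, Duke Math. J. 162 (2013).
\bibitem[BDR]{BDR} M. Bertolini, H. Darmon and V. Rotger, \emph{Beilinson--Flach elements and Euler systems II}, J. Algebraic Geom. 24 (2015).
\bibitem[Blo]{Blo} S. Bloch, \emph{Algebraic cycles and values of $L$-functions}, J. reine angew. Math. 350 (1984).
\bibitem[BCDT]{BCDT} C. Breuil, B. Conrad, F. Diamond and R. Taylor, \emph{On the modularity of elliptic curves over $\Q$}, J. Amer. Math. Soc. 14 (2001).
\bibitem[CW]{CW} J. Coates and A. Wiles, \emph{On the conjecture of Birch and Swinnerton-Dyer}, Invent. Math. 39 (1977).
\bibitem[DR]{DR} P. Deligne and M. Rapoport, \emph{Les sch\'emas de modules de courbes elliptiques}, Lecture Notes in Math. 349, Springer, 1973.
\bibitem[DS]{DS} R. K. Dennis and M. R. Stein, \emph{$K_2$ of radical ideals and semi-local rings revisited}, Lecture Notes in Math. 342, Springer, 1973.
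\bibitem[GJ]{GJ} S. Gelbart and H. Jacquet, \emph{A relation between automorphic representations of $\GL(2)$ and $\GL(3)$}, Ann. Sci. \'Ecole Norm. Sup. 11 (1978).
\bibitem[Jac]{Jac} H. Jacquet, \emph{Automorphic forms on $\GL(2)$, Part II}, Lecture Notes in Math. 278, Springer, 1972.
\bibitem[Kat]{Kat} K. Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque 295 (2004).
\bibitem[KLZ]{KLZ} G. Kings, D. Loeffler and S. L. Zerbes, \emph{Rankin--Eisenstein classes and explicit reciprocity laws}, Camb. J. Math. 5 (2017); arXiv:1503.02888.
\bibitem[Kub]{Kub} D. Kubert, \emph{Universal bounds on the torsion of elliptic curves}, Proc. London Math. Soc. 33 (1976).
\bibitem[Ku1]{Kur} M. Kurihara, \emph{The exponential homomorphisms for the Milnor $K$-groups and an explicit reciprocity law}, J. reine angew. Math. 498 (1998), 201--221.
\bibitem[Ku2]{Kur2} M. Kurihara, \emph{Exponential maps and explicit formulas}, Geom. Topol. Monogr. 3 (2000), 91--94.
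\bibitem[LLZ]{LLZ} A. Lei, D. Loeffler and S. L. Zerbes, \emph{Euler systems for Rankin--Selberg convolutions of modular forms}, Ann. of Math. 180 (2014).
\bibitem[Li]{Li} W.-C. W. Li, \emph{Newforms and functional equations}, Math. Ann. 212 (1975).
\bibitem[Ma1]{Maz1} B. Mazur, \emph{Modular curves and the Eisenstein ideal}, Publ. Math. IH\'ES 47 (1977).
\bibitem[Ma2]{Maz2} B. Mazur, \emph{Rational isogenies of prime degree}, Invent. Math. 44 (1978).
\bibitem[Ram]{Ram} D. Ramakrishnan, \emph{Modularity of the Rankin--Selberg $L$-series, and multiplicity one for $\mathrm{SL}(2)$}, Ann. of Math. 152 (2000).
\bibitem[SS]{SS} A. Shnidman and N. Sweeting, \emph{Griffiths non-vanishing in families of triple products of curves}, arXiv:2612.00332.
\bibitem[Wut]{Wut} C. Wuthrich, \emph{Self-points on elliptic curves}, Algebra Number Theory 3 (2009).
\end{thebibliography}

\end{document}
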